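\documentclass[a4paper,11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

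\title[Bounded distributions in arbitrary weight]{Bounded distributions and the cohomology of $p$-arithmetic groups in arbitrary weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a $\mathfrak p$-arithmetic subgroup of a quaternion algebra over a number field with completion $F$ at $\mathfrak p$. Over $\Q$, Rotger and Seveso proved that classes of degree one with values in harmonic cocycles lift uniquely to classes with values in bounded distributions. Our first goal is a comparison theorem with no restriction on the field, the weight, the slope or the degree: for every infinite-dimensional irreducible constituent of a locally analytic principal series of $\GL_2(F)$ with unitary central character, the bounded distributions have the same $\Gamma$-cohomology as all distributions.

Our second goal is to decide when bounded distributions exist. We show that a constituent which is not a twist of a locally algebraic representation has an invariant norm, and even an admissible unitary completion, if and only if it satisfies Emerton's necessary condition. It follows that every bounded harmonic cocycle comes from a bounded distribution, and we determine the weights in which the theorem of Rotger and Seveso holds for all groups and all unitary coefficients. Outside these weights it can fail already for a congruence subgroup of $\SL_2(\Z[i][1/3])$.
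\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\mathcal B$ be a quaternion algebra over a number field $L$, split at a prime $\mathfrak p$ above $p$, and let $\Gamma$ be a subgroup of finite index in the group of elements of reduced norm $1$ of an $\cO_L[1/\mathfrak p]$-order of $\mathcal B$. Put $F=L_{\mathfrak p}$ and let $\Sigma$ be the set of embeddings of $F$ into a large finite extension $E$ of $\Q_p$.

A weight $n=(n_\sigma)\in\Z_{\geq0}^\Sigma$ gives rise to two $\GL_2(F)$-modules. The module $C_{har}(\bV_n)$ of harmonic cocycles on the Bruhat--Tits tree detects automorphic forms which are Steinberg at $\mathfrak p$. The module $\cD^0_n$ of locally analytic distributions on $\PP^1(F)$ which kill the polynomials of degree $\leq n$ is the one against which logarithms can be integrated. Restriction to locally polynomial functions defines a map $r:\cD_n^0\to C_{har}(\bV_n)$. Let a superscript $b$ denote the vectors with bounded orbit, and let $W$ be a finite-dimensional representation of $\Gamma$ with an invariant lattice, for instance the one carrying the weights at the other primes above $p$. There is a commutative diagram
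\begin{equation}\label{square}
\begin{array}{ccc}
H^i(\Gamma,(\cD_n^0)^b\otimes W)&\longrightarrow&H^i(\Gamma,\cD_n^0\otimes W)\\
\downarrow&&\downarrow\\
H^i(\Gamma,C_{har}(\bV_n)^b\otimes W)&\longrightarrow&H^i(\Gamma,C_{har}(\bV_n)\otimes W).
\end{array}
\end{equation}

Rotger and Seveso \cite[Theorem 3.5]{RS} proved that the diagonal map of \eqref{square} is an isomorphism when $L=\Q$, $\mathcal B$ is indefinite, $\Gamma$ comes from an Eichler order, $n$ is even, $W$ is trivial and $i=1$. Their $\mathcal L$-invariant and their Abel--Jacobi map for Darmon cycles rest on this result. Seveso \cite{Se} later identified that invariant with the one of Fontaine and Mazur.

The lower arrow of \eqref{square} is governed by the integral structures of Teitelbaum \cite{Te}, Grosse-Kl\"onne \cite{GK} and Vign\'eras \cite{Vi} (cf.\ \cite[\S2]{Ge}), and we claim no novelty for it. The passage to distributions relies on the theorem of Amice--V\'elu and Vishik, or on its cohomological form due to Stevens. Over a general field these apply when
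\begin{equation}\label{small}
\sum_{\tau\in\Sigma}n_\tau<2(n_\sigma+1)\qquad\text{for all }\sigma\in\Sigma.
\end{equation}
This always holds if $F=\Q_p$, and it holds for the Bianchi cusp forms studied in \cite{BW}. It holds for only finitely many weights once $[F:\Q_p]\geq3$. For this reason the construction of $\mathcal L$-invariants over number fields by Gehrmann and Pati \cite{GP} assumes the automorphic representation to be non-critical; see also their discussion of \cite{CMP}.

The first goal of this paper is to compare bounded and arbitrary distributions without any condition of this kind. Theorem \ref{main} asserts that
\[
H^i(\Gamma,(\Pi')^b\otimes W)\overset{\sim}{\longrightarrow}H^i(\Gamma,\Pi'\otimes W)\qquad\text{for all }i\geq0
\]
whenever $\Pi$ has a unitary central character and is a successive extension of infinite-dimensional irreducible constituents of locally analytic principal series of $\GL_2(F)$. Here $\Pi'$ is the continuous dual. The slopes are arbitrary and the weights need not be integers. In particular \emph{the upper arrow of \eqref{square} is always an isomorphism}. The same theorem shows that \emph{in every weight, every bounded harmonic cocycle is the restriction of a bounded distribution}.

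The second goal, to which \S\ref{S4} is devoted, is to decide when $(\Pi')^b$ is non-zero. For irreducible $\Pi$ this amounts to the existence of a continuous invariant norm. Emerton \cite{Em} gave a necessary condition on the slope. For $F=\Q_p$ the converse comes from the work of Colmez \cite{Col} and Berger--Breuil \cite{BB} on $(\varphi,\Gamma)$-modules. For general $F$, De Ieso \cite{DI} described the universal unitary completions, and patching produces norms at the points of an eigenvariety \cite{BHS}, but to our knowledge the converse was not known. Theorem \ref{norms} proves it for every $F$ and every constituent which is not a twist of a locally algebraic representation. It provides moreover an embedding into an \emph{admissible} unitary Banach representation.

The two results are combined in Theorem \ref{harmonic}: \emph{the diagonal map of \eqref{square} is an isomorphism for all $\Gamma$, $W$ and $i$ if and only if \eqref{small} holds}, and then all four arrows are isomorphisms.

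The proofs start from the presentation of a principal series as the cokernel of an operator $1-U$, due to Kohlhaase and Schraen \cite{KS}. The point is to bound $1-U$ from below when $U$ has large norm. We restrict to a free cocompact subgroup $\Lambda$, which turns $1-U$ into a square matrix over the $p$-adically completed group algebra of $\Lambda$. If this matrix is invertible at some unitary character of $\Lambda$, the bound follows from the theory of free ideal rings. If not, the representation has an invariant norm, and the bound follows from that.

The last section treats two particular cases. In \S\ref{S61} we recover the theorem of \cite{RS}. In \S\ref{S62} we exhibit, for a congruence group over an imaginary quadratic field and trivial $W$, a class in $H^1(\Gamma,C_{har}(\bV_n))$ which has no lift to $H^1(\Gamma,\cD_n^0)$. That class is not cuspidal. We do not decide whether the classes of classical cusp forms always lift when \eqref{small} fails, and we prove nothing about the rationality of Darmon cycles.

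\section{Locally analytic representations of quaternion algebras}\label{S2}

\subsection{Quaternion algebras and the Bruhat--Tits tree}\label{S21}

Let $F/\Q_p$ be a finite extension with ring of integers $\cO_F$ and uniformizer $\pi$. Let $E/\Q_p$ be a finite extension containing the normal closure of $F$, with absolute value $|\cdot|$, ring of integers $\cO$, uniformizer $\varpi$ and residue field $k$. Put $G=\GL_2(F)$ and let $Z$ be its centre.

Write $\cV$ and $\cE$ for the sets of vertices and oriented edges of the tree $\cT$ of $G$. An edge $e$ has a source $s(e)$, a target $t(e)$ and an opposite $\bar e$, and the ends leaving through $e$ form a compact open set $U_e\subset\PP^1(F)$. We write $e'\to e$ if $t(e')=s(e)$ and $e\neq\bar{e'}$. Thus
\begin{equation}\label{partition}
U_{e'}=\bigsqcup_{e'\to e}U_e .
\end{equation}
Let $e_*$ be the edge with $U_{e_*}=\cO_F$ and put $v_*=s(e_*)$. For $m\geq0$, let $\cE_m(v)$ be the set of edges pointing away from a vertex $v$ whose source is at distance $m$ from $v$. The corresponding sets $U_e$ partition $\PP^1(F)$.

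Throughout, $\Gamma$ denotes a subgroup of $G$ with finitely many orbits on $\cV$ and with vertex stabilizers of type $FP_\infty$. The edge stabilizers and $\Gamma$ itself are then of type $FP_\infty$ \cite[Proposition 1.1]{Bro}, so the cohomology of all these groups commutes with filtered colimits. The groups of the introduction satisfy this assumption, because their vertex stabilizers are arithmetic \cite{BS}. We call a representation of $\Gamma$ \emph{unitary} if it is finite-dimensional over a finite extension of $E$ and has an invariant lattice. Tensor products are over $E$ unless otherwise indicated.

We also fix a finitely generated free subgroup $\Lambda\subset G$ acting freely on $\cT$ with finite quotient. Such subgroups exist by \cite{Ih}. When $\mathcal B$ is totally definite, any torsion-free group $\Gamma$ as in the introduction is an example.

\subsection{Principal series}\label{S22}

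By a \emph{representation of $G$} we mean a locally $\Q_p$-analytic representation on an $E$-vector space of compact type, on which $Z$ acts by a character with values in $\cO^\times$.

Let $\eta,\delta:F^\times\to E^\times$ be continuous characters with $|\eta^2\delta|=1$. Let $A_\emptyset(\eta,\delta)$ be the space of locally analytic functions $f:F\to E$ such that $\delta(y)f(1/y)$ extends analytically to $y=0$. We regard them as sections of a line bundle on $\PP^1(F)$, with the action
\[
(gf)(x)=\eta(\det g)\,\delta(a-cx)\,f\Big(\frac{dx-b}{a-cx}\Big),\qquad g=\begin{pmatrix}a&b\\c&d\end{pmatrix}.
\]
In particular
\begin{equation}\label{dilation}
\Big(\begin{pmatrix}\pi^j&b\\0&1\end{pmatrix}f\Big)(x)=(\eta\delta)(\pi)^jf\Big(\frac{x-b}{\pi^j}\Big),\qquad |(\eta\delta)(\pi)|=|\delta(\pi)|^{1/2}.
\end{equation}

Near $1$ we have $\delta=\prod_\sigma\sigma^{n_\sigma}$ for unique $n_\sigma\in E$. Put $J(\delta)=\{\sigma:n_\sigma\in\Z_{\geq0}\}$. We say that $\delta$ is \emph{algebraic} if $J(\delta)=\Sigma$ and $\delta=\prod\sigma^{n_\sigma}$ on all of $F^\times$. Let $\partial_\sigma$ be the derivative with respect to $\sigma(x)$. For $J\subset J(\delta)$, let $A_J(\eta,\delta)$ be the closed subrepresentation killed by $\partial_\sigma^{n_\sigma+1}$ for all $\sigma\in J$, and set
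\[
A(\eta,\delta):=A_{J(\delta)}(\eta,\delta).
\]
For $S\subset J(\delta)$ put $\eta_S=\eta\prod_{\sigma\in S}\sigma^{n_\sigma+1}$ and $\delta_S=\delta\prod_{\sigma\in S}\sigma^{-2n_\sigma-2}$, so that $J(\delta_S)=J(\delta)\setminus S$. For $\sigma\in J(\delta)\setminus J$, the operator $\partial_\sigma^{n_\sigma+1}$ gives an exact sequence
\[
0\to A_{J\cup\{\sigma\}}(\eta,\delta)\to A_J(\eta,\delta)\to A_J(\eta_{\{\sigma\}},\delta_{\{\sigma\}})\to0 .
\]
Hence $A_\emptyset(\eta,\delta)$ has a finite filtration by closed subrepresentations, beginning with $A(\eta,\delta)$, whose graded pieces are
\begin{equation}\label{pieces}
A(\eta_S,\delta_S),\qquad S\subset J(\delta).
\end{equation}

When $J(\delta)=\Sigma$, let $\bP_n$ be the space of polynomials in the $\sigma(x)$ of degree at most $n_\sigma$ in each $\sigma(x)$. Let $|\cdot|_F$ be the normalized absolute value of $F$, viewed as a character with values in $\Q^\times\subset E^\times$. We use the following known facts.

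\begin{proposition}\label{irred}
\begin{enumerate}
\item[(i)] If $J(\delta)\neq\Sigma$, then $A(\eta,\delta)$ is topologically irreducible.
\item[(ii)] If $J(\delta)=\Sigma$, then $A(\eta,\delta)$ is irreducible unless $\delta$ or $\delta|\cdot|_F^2$ is algebraic.
\item[(iii)] If $\delta$ is algebraic, then $\St_n:=A(\eta,\delta)/\bP_n$ is irreducible. It is the only non-zero proper subrepresentation of $A(\eta|\cdot|_F,\delta|\cdot|_F^{-2})$, where it has finite codimension.
\end{enumerate}
\end{proposition}

For (i) see \cite[\S2]{Sch} and \cite[\S4]{Br}. In (ii) and (iii) the representation is a twist of the tensor product of $\bP_n$ with a smooth principal series, and the assertions follow from the smooth theory and \cite{Pr}.

\begin{definition}
A representation of $G$ is \emph{basic} if it is an irreducible $A(\eta,\delta)$ or one of the representations $\St_n$.
\end{definition}

By \eqref{pieces}, the basic representations are exactly the infinite-dimensional irreducible constituents of the principal series with unitary central character.

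\subsection{Bounded cochains}\label{S23}

Let $\Pi$ be a representation of $G$. Its strong dual $D=\Pi'$ is a nuclear Fr\'echet space, and $\Pi\mapsto\Pi'$ is exact \cite[\S1]{ST}. Let $D^b$ be the subspace of vectors whose $G$-orbit is bounded.

Let $C(\cV,D)$ be the module of functions $\cV\to D$, and $C_0(\cE,D)$ that of functions $c:\cE\to D$ with $c(\bar e)=-c(e)$. As $\cT$ is a tree, the rule $(\partial\phi)(e)=\phi(s(e))-\phi(t(e))$ gives an exact sequence
\begin{equation}\label{treeseq}
0\to D\to C(\cV,D)\overset{\partial}{\to}C_0(\cE,D)\to0 .
\end{equation}

\begin{definition}
A function $\phi\in C(\cV,D)$ is \emph{bounded} if $\{g\phi(g^{-1}v_*):g\in G\}$ is bounded in $D$. Bounded elements of $C_0(\cE,D)$ are defined in the same way, using $e_*$. They form submodules $C^b(\cV,D)$ and $C_0^b(\cE,D)$, and we put
\[
H^1_b(D):=\operatorname{coker}\big(\partial:C^b(\cV,D)\to C_0^b(\cE,D)\big).
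\]
\end{definition}

The kernel of this map is $D^b$.

\begin{lemma}\label{six}
Let $0\to D_1\to D_2\to D_3\to0$ be dual to an exact sequence of representations of $G$. There is an exact sequence
\[
0\to D_1^b\to D_2^b\to D_3^b\to H^1_b(D_1)\to H^1_b(D_2)\to H^1_b(D_3)\to0 .
\]
\end{lemma}

\begin{proof}
Since $E$ is locally compact, bounded subsets of a nuclear Fr\'echet space are relatively compact, and compact sets lift along surjections of Fr\'echet spaces. So every bounded subset of $D_3$ lies in the image of a bounded subset of $D_2$. The stabilizers in $G$ of vertices and edges are compact modulo $Z$, so they act equicontinuously. It follows that $C^b(\cV,-)$ and $C_0^b(\cE,-)$ preserve the exactness of the sequence, and the snake lemma applies.
\end{proof}

The next lemma extends the argument of \cite[Proposition 3.7]{RS} to all degrees.

\begin{lemma}\label{compare}
If $H^1_b(D)=0$, then $H^i(\Gamma,D^b\otimes W)\to H^i(\Gamma,D\otimes W)$ is an isomorphism for all $\Gamma$, all unitary $W$ and all $i\geq0$.
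\end{lemma}

\begin{proof}
Let $W^\circ\subset W$ be an invariant lattice. Let $B$ run through the bounded $\cO$-submodules of $D$ stable under the stabilizer of $v_*$ in $G$. These form a directed set, and every bounded subset of $D$ lies in one of them. Put $B_{gv_*}=gB$. Then $C^b(\cV,D)\otimes W$ is the directed union of the $\Gamma$-modules $\prod_v(B_v\otimes_\cO W^\circ)$. By Shapiro's lemma and our finiteness assumptions,
\begin{align*}
H^i(\Gamma,C^b(\cV,D)\otimes W)&=\varinjlim_B\bigoplus_{v\in\Gamma\backslash\cV}H^i(\Gamma_v,B_v\otimes_\cO W^\circ)\\
&=\bigoplus_{v\in\Gamma\backslash\cV}H^i(\Gamma_v,D\otimes W)=H^i(\Gamma,C(\cV,D)\otimes W).
\end{align*}
The same argument applies to unoriented edges, twisting the action of each stabilizer by its orientation character. By hypothesis the bounded analogue of \eqref{treeseq} is exact, and the five lemma concludes the proof.
\end{proof}

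\section{$p$-adic integration and a comparison theorem}\label{S3}

\subsection{The cohomology of bounded distributions}\label{S31}

\begin{theorem}\label{main}
Let $\Pi$ be a representation of $G$ with a finite filtration by closed subrepresentations whose graded pieces are basic. Then $H^1_b(\Pi')=0$, and
\[
H^i(\Gamma,(\Pi')^b\otimes W)\longrightarrow H^i(\Gamma,\Pi'\otimes W)
\]
is an isomorphism for all $\Gamma$, all unitary $W$ and all $i\geq0$.
\end{theorem}

\begin{remark}
The map is induced by an inclusion of $G$-modules, so it commutes with the Hecke operators whenever these are defined. Finite-dimensional constituents cannot be allowed. Indeed, if $n\neq0$ then $\bP_n'$ has no non-zero bounded vector, while $H^1(\Lambda,\bP_n')\neq0$ because $\Lambda$ has negative Euler characteristic.
\end{remark}

The proof occupies the rest of \S\ref{S3}. Fix $A=A(\eta,\delta)$. Choose $h\geq1$ so large that $\delta(1+\pi^hy)$ is given on $\cO_F$ by a power series in the $\sigma(y)$ whose coefficients lie in $\cO$ and tend to zero.

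Let $\cA_{e_*}\subset A$ consist of the functions supported on $\cO_F$ which are given on each coset $a+\pi^h\cO_F$ by a power series in the $\sigma((x-a)/\pi^h)$ with coefficients tending to zero. Such a function vanishes on a whole coset if it vanishes near one of its points. The maximum of the absolute values of the coefficients makes $\cA_{e_*}$ a Banach space with an orthonormal basis of monomials. By the choice of $h$, the stabilizer of $e_*$ acts on it isometrically. We may therefore put $\cA_{ge_*}=g\cA_{e_*}$, with the transported norm. Elements of $\cA_e$ are supported on $U_e$, and for each vertex $v$
\begin{equation}\label{LB}
A=\varinjlim_m\bigoplus_{e\in\cE_m(v)}\cA_e
\end{equation}
as locally convex spaces.

Let $e'\to e$. Up to isometries, restriction to $U_e$ is the map $\cA_{e'}\to\cA_e$ given by $f(x)\mapsto(\eta\delta)(\pi)^{-1}f(\pi x)$ on $\cO_F$. It is therefore compact, of norm at most $|\delta(\pi)|^{-1/2}$.

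Let $M=\bigoplus_{e\in\cE}\cA_e$, with the maximum norm, and let $\widehat M$ be its completion. The group $G$ acts isometrically on both and commutes with the operator
\begin{equation}\label{U}
(U\xi)(e)=\sum_{e'\to e}\xi(e')|_{U_e},\qquad\|U\|\leq|\delta(\pi)|^{-1/2}.
\end{equation}
The following is a form of the presentation in \cite{KS}.

\begin{lemma}\label{present}
The map $\xi\mapsto\sum_e\xi(e)$ identifies $M/(1-U)M$ with $A$. A linear form on $A$ is continuous if and only if it is bounded on each $\cA_e$, and it lies in $(A')^b$ if and only if it is bounded on $M$.
\end{lemma}

\begin{proof}
The map is onto by \eqref{LB} and kills $(1-U)M$ by \eqref{partition}. Let $\xi$ be in its kernel and choose $m$ such that the ball of radius $m$ around $v_*$ contains the support of $\xi$. Every path without backtracking leaves this ball through an edge of $\cE_m(v_*)$. Replacing components $f$ by $Uf$ finitely many times, we see that $\xi$ is congruent modulo $(1-U)M$ to an element supported on $\cE_m(v_*)$. The components of that element have disjoint supports and sum zero, so they vanish. The remaining assertions follow from \eqref{LB} and the transitivity of $G$ on $\cE$.
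\end{proof}

We say that an operator $T$ is \emph{bounded below} if $\|T\xi\|\geq c\|\xi\|$ for some $c>0$ and all $\xi$. Theorem \ref{main} will be deduced from the following estimate.

\begin{proposition}\label{below}
If $\delta$ is not algebraic, then $1-U$ is bounded below on $\widehat M$.
\end{proposition}

Let $\|\cdot\|_u$ be the quotient seminorm on $A=M/(1-U)M$. It is continuous and $G$-invariant. We first treat the case in which it is a norm. The idea that an invariant norm forces exactness on the tree appears, for finite-dimensional coefficient systems, in \cite{Vi}.

\begin{lemma}\label{normbelow}
If $\|\cdot\|_u$ is a norm, then $1-U$ is bounded below.
\end{lemma}

\begin{proof}
For $\xi\in M$ and $v\in\cV$, \eqref{partition} gives the identity
\[
\sum_{s(e)=v}\big(\xi(e)-\xi(\bar e)\big)=\sum_{s(e)=v}\big((1-U)\xi\big)(e)\qquad\text{in }A.
\]
Sum it over the vertices $v$ which are closer to $s(e_*)$ than to $t(e_*)$. On the left all terms cancel except that of $e_*$. Hence
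\begin{equation}\label{flux}
\|\xi(e_*)-\xi(\bar e_*)\|_u\leq\|(1-U)\xi\|.
\end{equation}

Suppose that there are $\xi_j\in M$ with $\|\xi_j\|=1$ and $(1-U)\xi_j\to0$. After translating by $G$ we may assume that $\|\xi_j(e_*)\|=1$. For each $e$, the sequence $(U\xi_j)(e)$ stays in a compact subset of $\cA_e$. Passing to a subsequence, we get $\xi_j(e_*)\to f$ in $\cA_{e_*}$ and $\xi_j(\bar e_*)\to f'$ in $\cA_{\bar e_*}$, with $\|f\|=1$. By \eqref{flux} we have $\|f-f'\|_u=0$, so $f=f'$. This is impossible, since $f$ and $f'$ have disjoint supports.
\end{proof}

\subsection{Matrices over completed free group algebras}\label{S32}

Let $R^\circ$ be the $\varpi$-adic completion of $\cO[\Lambda]$ and let $R=R^\circ[1/\varpi]$, a Banach algebra with unit ball $R^\circ$. A unitary representation $(\tau,W)$ of $\Lambda$ extends to $R$. An $m\times m$ matrix $\Phi$ over $R$ acts on the right on the left module $R^m$ of rows, and
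\begin{equation}\label{homs}
\operatorname{Hom}_R(R^m/R^m\Phi,W)=\ker\big(\tau(\Phi):W^m\to W^m\big).
\end{equation}

An $m\times m$ matrix over a ring is \emph{full} if it is not the product of an $m\times(m-1)$ matrix and an $(m-1)\times m$ matrix. We need two classical theorems.
\begin{enumerate}
\item[(F1)] Over the group algebra of $\Lambda$ over a field, every submodule of a free module is free (Cohn \cite{Co}, Lewin \cite{Le1}).
\item[(F2)] A full matrix over $\bar k[\Lambda]$ becomes invertible under some representation $\Lambda\to\GL_N(\bar k)$.
\end{enumerate}
For (F2), a full matrix is invertible over the universal field of fractions of $\bar k[\Lambda]$, which is the free skew field (\cite[Chapter 7]{Co}, \cite{Le2}). By Amitsur's description of that field \cite{Am}, the finitely many entries of the inverse can be evaluated at generic matrices of a suitable size.

By (F1), a full matrix is injective. Indeed its image is free, so its kernel is a free direct summand. If the kernel were non-zero the image would have rank less than $m$.

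\begin{proposition}\label{matrices}
Let $\Phi$ be a square matrix over $R$.
\begin{enumerate}
\item[(i)] If $\tau_0(\Phi)$ is invertible for some character $\tau_0:\Lambda\to\cO^\times$, then $\Phi$ is bounded below.
\item[(ii)] If $\tau(\Phi)$ is invertible for every unitary representation $\tau$, then $\Phi$ is invertible.
\end{enumerate}
\end{proposition}

\begin{proof}
The first step is modelled on Langton's semistable reduction \cite{La}. Call two square matrices \emph{associated} if, after adding identity blocks, they differ by left and right multiplication by invertible matrices over $R$. The hypotheses and the conclusions are unchanged on passing to an associated matrix, and we may replace $E$ by a finite unramified extension.

(i) Consider all matrices with entries in $R^\circ$ which are associated with $\Phi$, over all such extensions. Choose one, say $\Psi$ of size $m$, for which the valuation of $\det\tau_0(\Psi)$ is minimal. We claim that its reduction $\bar\Psi$ is full over $\bar k[\Lambda]$. Otherwise, after an unramified extension, $\Psi=XY+\varpi C$, where $X$, $Y$, $C$ have entries in $R^\circ$, $X$ has $m-1$ columns and $Y$ has $m-1$ rows. In the matrix
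\[
\Psi_1=\begin{pmatrix}C&-X\\Y&\varpi I_{m-1}\end{pmatrix}
\]
the Schur complement of the lower right block is $\varpi^{-1}\Psi$. So $\Psi_1$ is associated with $\Psi$, and
\[
\det\tau_0(\Psi_1)=\varpi^{m-1}\varpi^{-m}\det\tau_0(\Psi).
\]
This contradicts minimality. Thus $\bar\Psi$ is full, hence injective, and $\Psi$ is an isometry of $R^m$ onto its image.

(ii) Take $\tau_0$ trivial and let $\Psi$ be as above. If $\bar\Psi$ is surjective, then it is invertible, and so is $\Psi$. Suppose that its cokernel $P$ is non-zero.

We first map $P$ to a finite-dimensional module, by the linear form of M.~Hall's argument for free groups. Let $x_1,\dots,x_m$ be the given generators of $P$ and let $\ell$ bound the lengths of the words occurring in $\bar\Psi$. Let $P_0\subset P$ be the $k$-span of the $wx_i$, for $w$ of length at most $\ell$. For each free generator $\gamma$ of $\Lambda$, extend the injection $\gamma:P_0\cap\gamma^{-1}P_0\to P_0$ to a linear automorphism of $P_0$. This defines a representation $\bar\tau_1$ of $\Lambda$ on $P_0$ with $\bar\tau_1(w)x_i=wx_i$ for all $w$ of length at most $\ell$. The non-zero column $(x_i)$ is therefore killed by $\bar\tau_1(\bar\Psi)$.

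By (F2) there is also a representation $\bar\tau_2$ such that $\bar\tau_2(\bar\Psi)$ is invertible. Taking multiples and enlarging $k$, we may assume that both take values in $\GL_N(k)$. Lift them to $\tau_1,\tau_2:\Lambda\to\GL_N(\cO)$ and define $\rho_y:\Lambda\to\GL_N(\cO[[y]])$ on the free generators by
\[
\rho_y(\gamma)=(1-y)\tau_1(\gamma)+y\,\tau_2(\gamma).
\]
The reduction of $\det\rho_y(\Psi)\in\cO[[y]]$ is the expansion of a rational function of $y$ which vanishes at $y=0$ and does not vanish at $y=1$. By Weierstrass preparation, $\det\rho_y(\Psi)$ has a zero $y_0$ with $|y_0|<1$ in a finite extension of $E$. The unitary representation $\rho_{y_0}$ contradicts the hypothesis.
\end{proof}

\subsection{Proof of the comparison theorem}\label{S33}

\begin{lemma}\label{fredholm}
There is a square matrix $\Phi$ over $R$ with the following properties.
\begin{enumerate}
\item[(i)] The operator $1-U$ on $\widehat M$ is bounded below, respectively bijective, if and only if $\Phi$ is.
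\item[(ii)] If $(\tau,W)$ is unitary and $\tau(\Phi)$ is singular, there is a non-zero $\Lambda$-equivariant map $A\to W$ which is bounded for $\|\cdot\|_u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H$ be the sum of the $\cA_e$ over a set of representatives for the finite set $\Lambda\backslash\cE$. As $\Lambda$ acts freely, $\widehat M=R\,\widehat\otimes\,H$. The operator $U$ is $R$-linear, and $U(1\otimes f)=\sum_\gamma\gamma\otimes U_\gamma f$ for finitely many compact operators $U_\gamma$ on $H$. Split an orthonormal basis so as to write $H=H_0\oplus H_1$, where $H_0$ has finite dimension and every $U_\gamma$ followed by the projection to $H_1$ has norm less than $1$.

Write $1-U$ as a block matrix for the decomposition $\widehat M=(R\otimes H_0)\oplus(R\,\widehat\otimes\,H_1)$. Its lower right block is invertible, by the geometric series. Let $\Phi$ be the Schur complement of that block, an endomorphism of the finite free module $R\otimes H_0$. Then $1-U$ is obtained from $\Phi\oplus\mathrm{Id}$ by composing on both sides with topological $R$-linear automorphisms of $\widehat M$. This proves (i).

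If $\tau(\Phi)$ is singular, \eqref{homs} gives a non-zero continuous $R$-linear map $\widehat M\to W$ which kills $(1-U)\widehat M$. Its restriction to the dense subspace $M$ is non-zero and factors through $A$ by Lemma \ref{present}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{below}]
If $\tau(\Phi)$ is invertible for some character $\tau:\Lambda\to\cO^\times$, apply Proposition \ref{matrices}(i) and Lemma \ref{fredholm}(i).

Otherwise each of the infinitely many characters $\tau$ gives a non-zero linear form on $A$ which is bounded for $\|\cdot\|_u$. These forms are linearly independent, as $\Lambda$ acts on them by distinct characters. The null space of $\|\cdot\|_u$ is thus a closed subrepresentation of infinite codimension. Since $\delta$ is not algebraic, it is zero by Proposition \ref{irred}. Now Lemma \ref{normbelow} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
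By Lemma \ref{compare} it is enough to show that $H^1_b(\Pi')=0$. By Lemma \ref{six}, this property passes to extensions and to closed subrepresentations of $\Pi$. By Proposition \ref{irred} we may therefore assume that $\Pi=A(\eta,\delta)$ with $\delta$ not algebraic.

For $\mu\in A'$, write $\|\mu\|_e$ for the norm of its restriction to $\cA_e$. Let $c\in C_0^b(\cE,A')$. For every $m$ there is a constant $C_m$ such that
\begin{equation}\label{Cm}
\|c(e')\|_e\leq C_m\qquad\text{whenever the distance from $s(e')$ to $s(e)$ is at most $m$.}
\end{equation}
Write $c=\partial\phi$ with $\phi\in C(\cV,A')$, and define a linear form on $M$ by $\psi(\xi)=\sum_e\phi(s(e))(\xi(e))$. For $f\in\cA_e\subset M$ we have
\[
\psi((1-U)f)=\phi(s(e))(f)-\phi(t(e))(f)=c(e)(f).
\]
So $\psi\circ(1-U)$ is bounded on $M$, and by Proposition \ref{below} the form $\psi$ is bounded on $(1-U)M$. By Hahn--Banach there is a bounded form $\psi_1$ on $M$ which agrees with $\psi$ on that subspace. By Lemma \ref{present}, $\psi-\psi_1$ is given by some $\mu\in A'$.

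Put $\phi_1=\phi-\mu$. Then $\partial\phi_1=c$ and $\|\phi_1(s(e))\|_e\leq\|\psi_1\|$ for all $e$. If $e\in\cE_m(v)$, then $\phi_1(v)-\phi_1(s(e))$ is the sum of the values of $c$ along the path from $v$ to $s(e)$. Hence \eqref{Cm} gives
\[
\|\phi_1(v)\|_e\leq\max(\|\psi_1\|,C_m)\qquad\text{for all }v\in\cV,\ e\in\cE_m(v).
\]
In view of \eqref{LB}, this says that $\phi_1\in C^b(\cV,A')$.
\end{proof}

\section{Unitary completions}\label{S4}

Theorem \ref{main} leaves open whether $(\Pi')^b$ is zero. We now settle this for the basic representations with $J(\delta)\neq\Sigma$. The necessity of condition (a) below is due to Emerton \cite{Em}.

\begin{theorem}\label{norms}
Let $A=A(\eta,\delta)$ with $J(\delta)\neq\Sigma$. The following are equivalent.
\begin{enumerate}
\item[(a)] $|\delta(\pi)|\leq1$.
\item[(b)] $H^0(\Lambda,A'\otimes W)\neq0$ for some unitary representation $W$ of $\Lambda$.
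\item[(c)] $A$ has a continuous equivariant injection into an admissible unitary Banach representation of $G$.
\item[(d)] $A$ has a continuous $G$-invariant norm.
\item[(e)] $(A')^b\neq0$.
\end{enumerate}
\end{theorem}

We keep the notation of \S\ref{S3}. Let $\xi_*\in M$ be the function $\one_{\cO_F}$ placed at the edge $e_*$.

\begin{lemma}\label{notonto}
If $J(\delta)\neq\Sigma$ and $|\delta(\pi)|\leq1$, then $\xi_*\notin(1-U)\widehat M$.
\end{lemma}

\begin{proof}
Suppose that $(1-U)\xi=\xi_*$. The element $\xi_*$ is fixed by the translations by $\cO_F$, and $1-U$ is injective by Proposition \ref{below}. So $\xi$ is fixed by these translations too. Every edge $e$ is fixed by an open subgroup of them, so every component $f=\xi(e)$ is locally constant on $F$.

The function $\tilde f(y)=\delta(y)f(1/y)$ therefore satisfies $\sigma(y)\partial_\sigma\tilde f=n_\sigma\tilde f$ for all $\sigma$. Taking $\sigma\notin J(\delta)$, we see that its Taylor series at $0$ vanishes. Thus every $\xi(e)$ vanishes near $\infty$.

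If $e$ is reached from $e'$ by a path of $h$ steps without backtracking, then $U_e$ is one of the discs on which the elements of $\cA_{e'}$ are given by a single power series. If moreover $\infty\in U_e$, it follows that $\xi(e')$ vanishes on $U_e$. So $\zeta:=U^h\xi$ satisfies
\[
\zeta(e)=0\quad\text{if }\infty\in U_e,\qquad\qquad(1-U)\zeta=U^h\xi_* .
\]

For $x\in F$ and $j\in\Z$, let $e_j(x)$ be the edge attached to the disc $x+\pi^j\cO_F$, and let $a_j(x)$ be the value of $\zeta(e_j(x))$ at $x$. Among the edges $e'\to e_j(x)$, only $e_{j-1}(x)$ has $\infty\notin U_{e'}$. Hence
\[
a_j(x)-a_{j-1}(x)=\begin{cases}\one_{\cO_F}(x)&\text{if }j=h,\\0&\text{otherwise.}\end{cases}
\]
By \eqref{dilation} we have $|a_j(x)|\leq|\delta(\pi)|^{j/2}\|\zeta(e_j(x))\|$. This tends to $0$ as $j\to+\infty$, because $|\delta(\pi)|\leq1$ and $\zeta\in\widehat M$. Thus $a_j(x)=-\one_{\cO_F}(x)$ for all $j<h$ and all $x$.

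In particular $\zeta(e_{-h-1}(0))=-\one_{\cO_F}$. But a component at this edge is given by a single power series on $\pi^{-1}\cO_F$, and $\one_{\cO_F}$ is not.
\end{proof}

\begin{proof}[Proof of Theorem \ref{norms}]
Assume (a). By Lemmas \ref{notonto} and \ref{fredholm}(i), the matrix $\Phi$ is not invertible. By Proposition \ref{matrices}(ii), $\tau(\Phi)$ is singular for some unitary $\tau$. Lemma \ref{fredholm}(ii) then gives (b).

Assume (b), and let $\lambda:A\to W$ be continuous, non-zero and $\Lambda$-equivariant. Let $\mathcal H$ be the space of continuous functions $\varphi:G\to W$ such that
\[
\varphi(z\gamma g)=(\eta^2\delta)(z)\,\gamma\varphi(g)\qquad\text{for all }z\in Z,\ \gamma\in\Lambda,\ g\in G.
\]
The group $G$ acts by right translation. The set $Z\Lambda\backslash G/\GL_2(\cO_F)$ is finite. Hence the supremum norm makes $\mathcal H$ a unitary Banach representation, and its restriction to $\GL_2(\cO_F)$ is a closed subrepresentation of a finite sum of copies of the space of continuous functions $\GL_2(\cO_F)\to E$. So $\mathcal H$ is admissible. The map $f\mapsto(g\mapsto\lambda(gf))$ from $A$ to $\mathcal H$ is continuous, equivariant and non-zero. It is injective by Proposition \ref{irred}(i), which proves (c).

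Clearly (c) implies (d). A linear form which is bounded for a continuous invariant norm has a bounded orbit, so (d) implies (e) by Hahn--Banach. Finally, if (a) fails then $\|U\|<1$ by \eqref{U}. In that case $1-U$ is bijective on $\widehat M$, and $(A')^b=0$ by Lemma \ref{present}.
\end{proof}

\section{Distributions and harmonic cocycles}\label{S5}

Fix $n\in\Z_{\geq0}^\Sigma$, put $\delta=\prod\sigma^{n_\sigma}$ and choose $\eta$ with $|\eta^2\delta|=1$, enlarging $E$ if necessary. The choice of $\eta$ affects neither boundedness nor the action of $\SL_2(F)$. Let $\bV_n$ be the dual of $\bP_n$ and set
\[
\cD_n^0:=\big(A_\emptyset(\eta,\delta)/\bP_n\big)'.
\]
Let $C_{har}(\bV_n)$ be the module of functions $c:\cE\to\bV_n$ with $c(\bar e)=-c(e)$ and $\sum_{s(e)=v}c(e)=0$ for all $v$. The rule $c(e)(P)=\mu(P\cdot\one_{U_e})$ identifies it with $\St_n'$. Under this identification $C_{har}(\bV_n)^b$ consists of the cocycles for which the vectors $g\,c(g^{-1}e_*)$ are bounded in $\bV_n$, as in \cite[\S2.6]{RS}.

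Putting $Q=A_\emptyset(\eta,\delta)/A(\eta,\delta)$, we obtain an exact sequence
\begin{equation}\label{rseq}
0\to Q'\to\cD_n^0\overset{r}{\to}C_{har}(\bV_n)\to0 .
\end{equation}

\begin{theorem}\label{harmonic}
Let $F$ and $n$ be arbitrary.
\begin{enumerate}
\item[(i)] Both horizontal arrows of \eqref{square} are isomorphisms, for all $\Gamma$, all unitary $W$ and all $i\geq0$.
\item[(ii)] The map $r:(\cD_n^0)^b\to C_{har}(\bV_n)^b$ is surjective.
\item[(iii)] The following are equivalent:
\begin{enumerate}
\item[(a)] the weight $n$ satisfies \eqref{small};
\item[(b)] the map $r$ is injective on $(\cD_n^0)^b$;
\item[(c)] all four arrows of \eqref{square} are isomorphisms, for all $\Gamma$, all unitary $W$ and all $i$;
\item[(d)] the diagonal map of \eqref{square} is injective for $\Gamma=\Lambda$, $i=0$ and all unitary $W$.
\end{enumerate}
\end{enumerate}
\end{theorem}

\begin{proof}
By \eqref{pieces}, $Q$ has a filtration with basic graded pieces $A(\eta_S,\delta_S)$, for $\emptyset\neq S\subset\Sigma$. So Theorem \ref{main} applies to $\St_n$, to $Q$ and to $A_\emptyset(\eta,\delta)/\bP_n$. This gives (i). Since $H^1_b(Q')=0$, Lemma \ref{six} applied to \eqref{rseq} gives (ii), with kernel $(Q')^b$.

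For the same reason, $(Q')^b$ has a filtration with graded pieces $(A(\eta_S,\delta_S)')^b$. By Theorem \ref{norms}, such a piece is non-zero exactly when $|\delta_S(\pi)|\leq1$, that is, when
\[
\sum_{\tau\in\Sigma}n_\tau\geq2\sum_{\sigma\in S}(n_\sigma+1).
\]
This holds for some non-empty $S$ if and only if it holds for a singleton. Hence (a) and (b) are equivalent. By (i) and (ii), (b) implies (c), and (c) trivially implies (d).

Suppose finally that (b) fails. Let $0=D_0\subset D_1\subset\cdots\subset Q'$ be the filtration dual to that of $Q$, and let $j$ be minimal with $(D_j/D_{j-1})^b\neq0$. By Theorem \ref{norms} there is a unitary $W$ with $H^0(\Lambda,(D_j/D_{j-1})\otimes W)\neq0$. On the other hand $D_{j-1}^b=0$, so Theorem \ref{main} shows that $H^1(\Lambda,D_{j-1}\otimes W)=0$. It follows that $H^0(\Lambda,D_j\otimes W)\neq0$. This space lies in the kernel of the right vertical arrow of \eqref{square}. By (i), (d) fails.
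\end{proof}

\begin{remark}
By (i), a class with values in harmonic cocycles lifts to $\cD_n^0$ if and only if it lifts to $(\cD_n^0)^b$, and the lifts correspond bijectively. Nothing is lost, in any weight, by building the integration theory on bounded distributions as in \cite{RS}. By (d), when \eqref{small} fails, uniqueness of lifts fails for a suitable $W$ for \emph{every} torsion-free $\Gamma$ coming from a totally definite quaternion algebra. The representation $W$ which we construct need not be algebraic.
\end{remark}

\section{Particular cases}\label{S6}

\subsection{The case $[F:\Q_p]\leq2$}\label{S61}

If $F=\Q_p$, then \eqref{small} always holds, and all four arrows of \eqref{square} are isomorphisms in every degree. In \cite{RS} the bounded distributions are defined through Morita duality and Teitelbaum's integral structure. They have bounded orbits, and they map onto $C_{har}(\bV_n)^b$. As $r$ is injective on $(\cD_n^0)^b$, the two definitions agree. Taking $i=1$ we recover \cite[Theorem 3.5]{RS} with coefficients in $E$.

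If $[F:\Q_p]=2$, then \eqref{small} reads $|n_1-n_2|\leq1$. The first excluded weight is $(2,0)$, and we now show that in this weight no twist $W$ is needed for a counterexample.

\subsection{The case $L$ imaginary quadratic and $n=(2,0)$}\label{S62}

Let $L\neq\Q(\sqrt{-3})$ be an imaginary quadratic field in which $p$ is inert, and let $N\geq3$ be an integer prime to $p$. Put
\[
\Gamma=\ker\big(\SL_2(\cO_L[1/p])\to\SL_2(\cO_L/N)\big).
\]
We regard $F=L_p$ as a subfield of $E$ through the embedding of weight $2$. Then $\bP:=\bP_n$ is the space of polynomials in $x$ of degree at most $2$.

\begin{theorem}\label{bianchi}
The map $H^1(\Gamma,\cD_n^0)\to H^1(\Gamma,C_{har}(\bV_n))$ is not surjective.
\end{theorem}

We use the following result of Menal-Ferrer and Porti \cite[Proposition 4.6]{MP}. Let $\Gamma_0\subset\SL_2(\mathbb C)$ be a torsion-free lattice with unipotent cusp stabilizers. For each class of cusps, choose a non-trivial element $\theta$ of the stabilizer and a non-zero vector $P\in\operatorname{Sym}^2\mathbb C^2$ fixed by it. Then the cycles $[\theta]\otimes P$ form a basis of $H_1(\Gamma_0,\operatorname{Sym}^2\mathbb C^2)$.

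This applies to the stabilizers in $\Gamma$ of the vertices and edges of $\cT$. Indeed they are torsion-free and commensurable with $\SL_2(\cO_L)$, and the eigenvalues of an element fixing a cusp are units of $\cO_L$ congruent to $1$ modulo $N$, hence equal to $1$. The statement descends to $L$, so it also holds with coefficients in $\bP$.

Write $\cO_L=\Z[\omega]$ and let $\theta_1,\theta_2\in\Gamma$ be the translations by $N$ and $N\omega$.

\begin{lemma}\label{cycle}
The class of $[\theta_1]\otimes\one_{\cO_F}$ in $H_1(\Gamma,\St_n)$ is non-zero.
\end{lemma}

\begin{proof}
For $s\in\PP^1(L)$, let $N_s\subset\SL_2(L)$ be the unipotent group fixing $s$, viewed as a line over $L$. Put $\cC_s=N_s\otimes_L\bP^{N_s}$ and $\cC=\bigoplus_s\cC_s$. For a smooth representation $X$ of $\SL_2(F)$ we define a map
\[
j_X:H_0(\Gamma,X\otimes\cC)\to H_1(\Gamma,X\otimes\bP),\qquad u\otimes\theta\otimes P\mapsto[\theta]\otimes(u\otimes P),
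\]
where $\theta$ is any non-trivial element of $\Gamma\cap N_s$ which fixes $u$.

To see that $j_X$ is well defined, let $\theta'=b\theta$, with $b\in L^\times$, be another choice. There is $P_1\in\bP$ with $(\theta-1)P_1=P$ and $(\theta'-1)P_1=bP$; for $s=\infty$ it is a multiple of $x$. The boundary of $([\theta|\theta']-[\theta'|\theta])\otimes u\otimes P_1$ shows that $[\theta']\otimes u\otimes P$ is homologous to $[\theta]\otimes u\otimes bP$, as required. The map factors through the coinvariants because inner automorphisms act trivially on homology. It is natural in $X$.

Let $\St$ be the smooth Steinberg representation, so that $\St_n=\St\otimes\bP$. It sits in the exact sequence
\[
0\to X_0\to X_1\to\St\to0,\qquad X_0=E[\cV],\quad X_1=E[\cE]/\langle e+\bar e\rangle,
\]
given by $v\mapsto\sum_{s(e)=v}e$ and $e\mapsto\one_{U_e}$. As $\Gamma$ acts without inversions, $X_0$ and $X_1$ are permutation modules. By Shapiro's lemma and the result quoted above, $j_{X_0}$ and $j_{X_1}$ are bijective.

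It follows that $j_{\St}$ is injective. Indeed, lift an element of its kernel to $y\in H_0(\Gamma,X_1\otimes\cC)$. Then $j_{X_1}(y)$ comes from $H_1(\Gamma,X_0\otimes\bP)$. So $y$ comes from $H_0(\Gamma,X_0\otimes\cC)$, and its image in $H_0(\Gamma,\St\otimes\cC)$ is zero.

It remains to show that $\one_{\cO_F}\otimes\theta_1\otimes1$ is non-zero in the direct summand $H_0(\Gamma_\infty,\St\otimes\cC_\infty)$ of $H_0(\Gamma,\St\otimes\cC)$. As a $\Gamma_\infty$-module, $\St$ is the space of compactly supported locally constant functions on $F$. An element of $\Gamma_\infty$ has diagonal $(a,a^{-1})$, where $a=\epsilon p^j$ with $\epsilon\in\cO_L^\times$, and $\epsilon^4=1$. It multiplies the Haar integral by $p^{-4j}$ and acts on $\cC_\infty$ by $a^4=p^{4j}$. Integration thus defines a $\Gamma_\infty$-invariant linear form on $\St\otimes\cC_\infty$ which does not vanish on our element.
\end{proof}

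\begin{proof}[Proof of Theorem \ref{bianchi}]
The module $C_{har}(\bV_n)$ is the full linear dual of $\St_n$, so $H^1(\Gamma,C_{har}(\bV_n))$ is dual to $H_1(\Gamma,\St_n)$. By Lemma \ref{cycle} it contains a class which is non-zero on $[\theta_1]\otimes\one_{\cO_F}$.

Let now $\mu$ be any cocycle of $\Gamma$ with values in $\cD_n^0$. Since $\theta_1$ and $\theta_2$ commute,
\[
(\theta_1-1)\mu(\theta_2)=(\theta_2-1)\mu(\theta_1).
\]
Let $l:F\to\Q_p$ be the $\Q_p$-linear form with $l(N)=0$ and $l(N\omega)=1$. The locally analytic function $f=l\cdot\one_{\cO_F}$ satisfies $\theta_1^{-1}f=f$ and $\theta_2^{-1}f=f+\one_{\cO_F}$. Evaluating the relation at $f$ gives $\mu(\theta_1)(\one_{\cO_F})=0$. So every class coming from $H^1(\Gamma,\cD_n^0)$ vanishes on $[\theta_1]\otimes\one_{\cO_F}$.
\end{proof}

\begin{thebibliography}{CMP}

\bibitem[Am]{Am} S.~A. Amitsur, \emph{Rational identities and applications to algebra and geometry}, J. Algebra \textbf{3} (1966).

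\bibitem[BW]{BW} D. Barrera Salazar, C. Williams, \emph{Exceptional zeros and $\mathcal L$-invariants of Bianchi modular forms}, Trans. Amer. Math. Soc. \textbf{372} (2019).

\bibitem[BB]{BB} L. Berger, C. Breuil, \emph{Sur quelques repr\'esentations potentiellement cristallines de $\GL_2(\Q_p)$}, Ast\'erisque \textbf{330} (2010).

\bibitem[BS]{BS} A. Borel, J.-P. Serre, \emph{Corners and arithmetic groups}, Comment. Math. Helv. \textbf{48} (1973).

\bibitem[Br]{Br} C. Breuil, \emph{Remarks on some locally $\Q_p$-analytic representations of $\GL_2(F)$ in the crystalline case}, in: Non-abelian fundamental groups and Iwasawa theory, London Math. Soc. Lecture Note Ser. \textbf{393} (2012).

\bibitem[BHS]{BHS} C. Breuil, E. Hellmann, B. Schraen, \emph{Une interpr\'etation modulaire de la vari\'et\'e trianguline}, Math. Ann. \textbf{367} (2017).

\bibitem[Bro]{Bro} K.~S. Brown, \emph{Finiteness properties of groups}, J. Pure Appl. Algebra \textbf{44} (1987).

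\bibitem[CMP]{CMP} M. Chida, C.~P. Mok, J. Park, \emph{On Teitelbaum type $\mathcal L$-invariants of Hilbert modular forms attached to definite quaternions}, J. Number Theory \textbf{147} (2015).

\bibitem[Co]{Co} P.~M. Cohn, \emph{Free ideal rings and localization in general rings}, Cambridge University Press, 2006.

\bibitem[Col]{Col} P. Colmez, \emph{La s\'erie principale unitaire de $\GL_2(\Q_p)$}, Ast\'erisque \textbf{330} (2010).

\bibitem[DI]{DI} M. De Ieso, \emph{Sur certains compl\'et\'es unitaires universels explicites pour $\GL_2(F)$}, Bull. Soc. Math. France \textbf{143} (2015).

\bibitem[Em]{Em} M. Emerton, \emph{$p$-adic $L$-functions and unitary completions of representations of $p$-adic reductive groups}, Duke Math. J. \textbf{130} (2005).

\bibitem[Ge]{Ge} L. Gehrmann, \emph{Automorphic $\mathcal L$-invariants for reductive groups}, arXiv:1912.05209.

\bibitem[GP]{GP} L. Gehrmann, M.~R. Pati, \emph{$\mathcal L$-invariants for cohomological representations of $\mathrm{PGL}(2)$ over arbitrary number fields}, arXiv:2109.14949.

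\bibitem[GK]{GK} E. Grosse-Kl\"onne, \emph{Integral structures in automorphic line bundles on the $p$-adic upper half plane}, Math. Ann. \textbf{329} (2004).

\bibitem[Ih]{Ih} Y. Ihara, \emph{On discrete subgroups of the two by two projective linear group over $\mathfrak p$-adic fields}, J. Math. Soc. Japan \textbf{18} (1966).

\bibitem[KS]{KS} J. Kohlhaase, B. Schraen, \emph{Homological vanishing theorems for locally analytic representations}, Math. Ann. \textbf{353} (2012).

\bibitem[La]{La} S.~G. Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. \textbf{101} (1975).

\bibitem[Le1]{Le1} J. Lewin, \emph{Free modules over free algebras and free group algebras: the Schreier technique}, Trans. Amer. Math. Soc. \textbf{145} (1969).

\bibitem[Le2]{Le2} J. Lewin, \emph{Fields of fractions for group algebras of free groups}, Trans. Amer. Math. Soc. \textbf{192} (1974).

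\bibitem[MP]{MP} P. Menal-Ferrer, J. Porti, \emph{Higher-dimensional Reidemeister torsion invariants for cusped hyperbolic $3$-manifolds}, J. Topol. \textbf{7} (2014); arXiv:1110.3718.

\bibitem[Pr]{Pr} D. Prasad, \emph{Locally algebraic representations of $p$-adic groups}, appendix to P. Schneider, J. Teitelbaum, \emph{$U(\mathfrak g)$-finite locally analytic representations}, Represent. Theory \textbf{5} (2001).

\bibitem[RS]{RS} V. Rotger, M.~A. Seveso, \emph{$\mathcal L$-invariants and Darmon cycles attached to modular forms}, arXiv:1004.3513.

\bibitem[ST]{ST} P. Schneider, J. Teitelbaum, \emph{Locally analytic distributions and $p$-adic representation theory, with applications to $\GL_2$}, J. Amer. Math. Soc. \textbf{15} (2002).

\bibitem[Sch]{Sch} B. Schraen, \emph{Repr\'esentations $p$-adiques de $\GL_2(L)$ et cat\'egories d\'eriv\'ees}, Israel J. Math. \textbf{176} (2010).

\bibitem[Se]{Se} M.~A. Seveso, \emph{The Teitelbaum conjecture in the indefinite setting}, Amer. J. Math. \textbf{135} (2013).

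\bibitem[Te]{Te} J. Teitelbaum, \emph{Modular representations of $\mathrm{PGL}_2$ and automorphic forms for Shimura curves}, Invent. Math. \textbf{113} (1993).

\bibitem[Vi]{Vi} M.-F. Vign\'eras, \emph{A criterion for integral structures and coefficient systems on the tree of $\mathrm{PGL}(2,F)$}, Pure Appl. Math. Q. \textbf{4} (2008).

\end{thebibliography}

\end{document}
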